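\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wOm}{\widehat{\Omega}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Frobenius towers of modules]{Frobenius towers of modules and lim Cohen--Macaulay sequences in dimension three}
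\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Bhatt--Hochster--Ma in mixed characteristic and dimension three: every three-dimensional complete Noetherian local domain of mixed characteristic with perfect residue field has a lim Cohen--Macaulay sequence. Such a ring need not have a perfectoid tower. We show that it always has a tower of modules which behaves in the same way under the Frobenius map.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a prime \(p\). Bhatt--Hochster--Ma \cite{BHM} introduced \emph{lim Cohen--Macaulay sequences} (Definition \ref{DefLimCM}) as an asymptotic substitute for small Cohen--Macaulay modules. In characteristic \(p\) they come from iterated Frobenius pushforwards. The conjecture of Bhatt--Hochster--Ma, as recorded in \cite[\S 1]{IS}, predicts that every complete Noetherian local domain with algebraically closed residue field has one. In dimension at most two the normalization is Cohen--Macaulay, so the question begins in dimension three.

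In mixed characteristic, the role of the Frobenius tower is played by the \emph{perfectoid towers} of Ishiro--Nakazato--Shimomoto \cite{INS}. Ishizuka \cite{Ish} constructed them from prisms and \(\delta\)-rings, and Ishiro--Shimomoto \cite{IS} showed that they are lim Cohen--Macaulay. This route cannot settle the conjecture directly: Yamaguchi \cite{Yam} found three-dimensional domains \(R\) with no perfectoid tower arising from \((R,(p))\). Moreover, in equal characteristic zero the conjecture is false in dimension three by Anghel--Chindea \cite{AC}, as is the small Cohen--Macaulay conjecture \cite{Chen,OAI1}.

In this paper, we show that the conjecture holds in dimension three whenever the residue characteristic is positive.

\begin{theorem}[Special case of Corollary \ref{CorLimCM}]\label{MainLimCM}
Every three-dimensional complete Noetherian local domain of mixed characteristic with perfect residue field has a lim Cohen--Macaulay sequence.
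\end{theorem}

Nothing is assumed about the singularities of \(R\), \(R/pR\) or \(R[1/p]\). The sequence comes from a more precise statement: the Frobenius projections of a perfectoid tower always exist on the level of modules.

\begin{theorem}[Theorem \ref{TowerDimThree}]\label{MainTower}
Let \(R\) be as in Theorem \ref{MainLimCM}. There are a power \(e\geq p\) of \(p\) and finitely generated \(\varpi\)-torsion-free modules \(M_0,M_1,\dots\) of dimension three over \(R[\varpi]=R[T]/(T^e-p)\), together with isomorphisms of \(R/pR\)-modules
\[
M_{n+1}/\varpi M_{n+1}\cong F_*(M_n/\varpi^pM_n)\qquad(n\geq 0).
\]
\end{theorem}

The proof has three steps. Over a ring which is smooth up to a very small power of \(p\), the Frobenius pushforward of a nearly projective module lifts to characteristic zero, and the lift is again nearly projective. So the operation can be iterated (Section \ref{SecTransform}). Next, a ring with regular generic fiber of dimension at most two has a finite cover of this kind. Here we use the perfectoid tower of a \(\delta\)-ring and almost purity (Section \ref{SecCovers}). Finally, we resolve \(R[1/p]\) by blowing up only \emph{two} elements. The blow-up has two charts, so modules on the covers of these charts can be glued without a cocycle condition (Section \ref{SecGluing}).

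As far as we know, lim Cohen--Macaulay sequences in mixed characteristic were previously available only for special rings, such as those with a small Cohen--Macaulay module, a lift of Frobenius or a perfectoid tower \cite{BHM,Ish,IS,HIS}. One motivation of \cite{BHM}, Serre's positivity conjecture, has recently been proved in \cite{OAI2}; we do not use that work. Our method gives no result in dimension four or more (Remark \ref{RemDim}).

Several techniques are borrowed. The lifting lemmas follow Elkik \cite{Elk} and Gabber--Ramero \cite[Chapter 3]{GR}. The perturbation in Proposition \ref{EtaleCover} is modeled on Kedlaya \cite{Ked} and Achinger \cite{Ach}, and on the use of tubular neighborhoods in \cite{Sch}. The double structures in Lemma \ref{CICover} go back to Ferrand \cite{Fer}. Lemma \ref{AlmostPurity} is a standard use of almost purity; compare the towers of Andreatta studied in \cite{HIS}.

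\section{Frobenius Towers of Modules}

In this section, we define the towers of Theorem \ref{MainTower} and show that they are lim Cohen--Macaulay.

\begin{definition}[\cite{BHM}]\label{DefLimCM}
Let \(R\) be a Noetherian local ring of dimension \(d\). A sequence \(\{M_n\}\) of finitely generated \(R\)-modules of dimension \(d\) is \emph{lim Cohen--Macaulay} if for one (equivalently, every) system of parameters \(\underline{x}\) we have
\[
\ell(H_i(\underline{x};M_n))=o(\nu(M_n))\qquad\text{for all } i\geq1.
\]
Here \(H_i\) is Koszul homology and \(\nu\) is the least number of generators.
\end{definition}

\begin{notation}
Fix a compatible system of \(p\)-power roots of \(p\). The letter \(e\) denotes a power of \(p\), and \(\varpi=p^{1/e}\). For a \(\Z_p\)-algebra \(B\), put \(B[\varpi]=B\otimes_{\Z_p}\Z_p[\varpi]\), so that \(B[\varpi]/\varpi=B/p\). Let \(C\) be a \(\Z_p[\varpi]\)-algebra, \(E\) a \(C\)-module and \(pj\leq e\). We write \(F_*(E/\varpi^{pj})\) for the restriction of scalars of \(E/\varpi^{pj}E\) along the \(p\)-th power map \(C/\varpi^j\to C/\varpi^{pj}\). ``Finite'' means finitely generated as a module.
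\end{notation}

\begin{definition}\label{DefTower}
Let \(R\) be a Noetherian local domain of mixed characteristic \((0,p)\). A \emph{Frobenius tower of modules} over \(R\) consists of \(e\geq p\) and finite \(\varpi\)-torsion-free \(R[\varpi]\)-modules \(\{M_n\}_{n\geq0}\) such that \(\dim M_0=\dim R\) and \(M_{n+1}/\varpi\cong F_*(M_n/\varpi^p)\) as \(R/p\)-modules for all \(n\).
\end{definition}

\begin{example}
Let \(R\) be a complete Noetherian local \(\delta\)-domain of mixed characteristic with perfect residue field and with \(R/p\) reduced. Let \(R_i=R^{1/p^i}\otimes_\Z\Z[p^{1/p^i}]\) be the perfectoid tower of \cite[Theorem 1.2]{Ish}, and take \(e=p\). The Frobenius projection \(R_{i+1}/p\to R_i/p\) is surjective with kernel \((\varpi)\). Hence \(M_n=R_{n+1}\) is a Frobenius tower of modules.
\end{example}

\begin{proposition}\label{TowerLimCM}
Let \(R\) be a complete Noetherian local domain of mixed characteristic with perfect residue field \(k\). Every Frobenius tower of modules over \(R\) is a lim Cohen--Macaulay sequence.
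\end{proposition}

\begin{proof}
Choose a finite extension \(\Lambda=W(k)[[x_2,\dots,x_d]]\subseteq R\), and regard \(N=M_0/\varpi\) as a \(\Lambda/p\)-module. The module \(M_n/\varpi^p\) has a filtration with \(p\) graded pieces \(M_n/\varpi\). By induction, \(M_n/p\) has a filtration with \(ep^n\) graded pieces \(F^n_*N\). Since \(M_n\) is \(p\)-torsion-free,
\[
\rank_\Lambda M_n=\rank_{\Lambda/p}(M_n/p)=ep^{nd}\rank_{\Lambda/p}N.
\]
The case \(n=0\) shows that \(N\) has positive rank. By \cite[Theorem 5.4]{BHM}, the sequence \(\{F^n_*N\}\) is lim Cohen--Macaulay over \(\Lambda/p\), and \(\nu(F^n_*N)=O(p^{n(d-1)})\). So for \(i\geq 1\),
\[
\ell(H_i(p,x_2,\dots,x_d;M_n))\leq ep^n\,\ell(H_i(x_2,\dots,x_d;F^n_*N))=o(p^{nd}).
\]
We conclude because \(\nu_R(M_n)\geq\rank_\Lambda M_n/\rank_\Lambda R\).
\end{proof}

\section{Construction of Frobenius Transforms}\label{SecTransform}

In this section, we lift Frobenius pushforwards to characteristic zero over rings which are close to being smooth (Proposition \ref{Transform}).

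\subsection{Lifting nearly projective modules}

Let \(B\) be a \(p\)-torsion-free Noetherian ring which is complete with respect to a non-zero-divisor \(\pi\).

\begin{definition}
Let \(\alpha\geq0\) be an integer. A finite module \(E\) over \(B\) (resp., over \(B/\pi^c\)) is \emph{\(\alpha\)-projective} if \(\pi^\alpha\cdot\mathrm{id}_E\) factors through a finite free module over \(B\) (resp., over \(B/\pi^c\)).
\end{definition}

\begin{lemma}\label{Idempotent}
Let \(u\) be a square matrix over \(B\) with \(u^2\equiv\pi^\alpha u \bmod \pi^c\), where \(c>2\alpha\). Then there is a matrix \(u'\equiv u\bmod\pi^{c-2\alpha}\) with \(u'^2=\pi^\alpha u'\).
\end{lemma}

\begin{proof}
Put \(z=(u^2-\pi^\alpha u)/\pi^{2\alpha}\). This matrix is divisible by \(\pi^{c-2\alpha}\) and commutes with \(u\). The series \(\rho(z)=((1+4z)^{-1/2}-1)/2\) lies in \(z\Z[[z]]\). Put \(u'=u+(2u-\pi^\alpha)\rho(z)\). Since \((2u-\pi^\alpha)^2=\pi^{2\alpha}(1+4z)\), we get \((2u'-\pi^\alpha)^2=\pi^{2\alpha}\), as required.
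\end{proof}

\begin{lemma}\label{Lifting}
\begin{enumerate}
\item Let \(E,E'\) be finite \(\pi\)-torsion-free \(B\)-modules with \(E\) \(\alpha\)-projective, and let \(c>\alpha\). Every map \(E/\pi^c\to E'/\pi^c\) is congruent modulo \(\pi^{c-\alpha}\) to a map \(E\to E'\). If the former is an isomorphism, so is the latter.
\item Let \(c>3\alpha\), and let \(\overline E\) be an \(\alpha\)-projective \(B/\pi^c\)-module in which the kernel of \(\pi^\alpha\) is \(\pi^{c-\alpha}\overline E\). Then there is a \(\pi\)-torsion-free \(\alpha\)-projective \(B\)-module \(E\) with \(E/\pi^{c-3\alpha}\cong\overline E/\pi^{c-3\alpha}\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Let \(g\) be the given map. Factor \(\pi^\alpha\) as \(E\xrightarrow{\iota}B^r\xrightarrow{\rho}E\), and lift \(g\rho\) to \(h\colon B^r\to E'\). Then \(h\iota\equiv\pi^\alpha g \bmod \pi^c\), so \(\pi^{-\alpha}h\iota\) is the required map. A map of finite \(\pi\)-torsion-free modules which is bijective modulo \(\pi\) is bijective by Nakayama's lemma.

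(2): Factor \(\pi^\alpha\) as \(\overline E\xrightarrow{\iota}(B/\pi^c)^r\xrightarrow{\rho}\overline E\). After enlarging \(r\), we may assume that \(\rho\) is surjective. Since \((\iota\rho)^2=\pi^\alpha\iota\rho\), Lemma \ref{Idempotent} gives an endomorphism \(u\) of \(B^r\) with \(u^2=\pi^\alpha u\) and \(u\equiv\iota\rho\bmod\pi^{c-2\alpha}\). The module \(E=B^r/\ker u\) is \(\pi\)-torsion-free, and \(u\) shows that it is \(\alpha\)-projective.

Let \(K\) be the kernel of \(B^r\to\overline E\). It suffices to show that \(K\) and \(\ker u\) have the same image in \((B/\pi^{c-3\alpha})^r\). If \(ux=0\), then \(\pi^\alpha\rho(x)=\rho\iota\rho(x)\in\pi^{c-2\alpha}\overline E\). By the hypothesis, \(\rho(x)\in\pi^{c-3\alpha}\overline E\), so \(x\in K+\pi^{c-3\alpha}B^r\). Conversely, if \(x\in K\), then \(ux\in\pi^{c-2\alpha}B^r\), and \(x-\pi^{-\alpha}ux\) lies in \(\ker u\).
\end{proof}

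\subsection{Frobenius transforms}

From now on, \(\alpha\)-projectivity refers to \(\pi=\varpi\).

\begin{definition}\label{DefBase}
A \emph{base ring} is a \(p\)-adically complete \(p\)-torsion-free Noetherian ring \(A\) such that \(A/p\) is a regular domain with a \(p\)-basis of two elements. That is, for some \(x_1,x_2\in A\), the monomials \(x_1^ix_2^j\) with \(0\leq i,j<p\) form a basis of \(A/p\) over its subring of \(p\)-th powers.
\end{definition}

A base ring \(A\) is a regular domain of dimension at most three, and so is \(A[\varpi]\). The map \(\mathbb{F}_p[x_1,x_2]\to A/p\) is relatively perfect, so its cotangent complex vanishes \cite[Lemma 6.5.13]{GR}. Thus, for a \(p\)-adically complete ring \(D\), a map \(A\to D/p^N\) lifts uniquely to \(D\) once lifts of the images of \(x_1,x_2\) are chosen. In particular, \(A\) is a \(\delta\)-ring with Frobenius lift \(\varphi(x_i)=x_i^p\), and \(\varphi\) is finite free of rank \(p^2\). We write \(\wOm\) for the \(p\)-adic completion of the module of absolute K\"ahler differentials. Then \(\wOm_A\) is free on \(dx_1,dx_2\).

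\begin{definition}\label{DefSmooth}
Let \(A\) be a base ring and \(\eps\geq1\) an integer. A finite \(A[\varpi]\)-algebra \(C\) is \emph{\(\eps\)-smooth} if the following hold.
\begin{enumerate}
\item As an \(A[\varpi]\)-module, \(C\) is reflexive and \(\eps\)-projective.
\item There is \(\gamma\in C\otimes_{A[\varpi]}C\) which is killed by all \(c\otimes1-1\otimes c\) and whose image under multiplication is \(\varpi^\eps\).
\end{enumerate}
\end{definition}

In this case \(C[1/p]\) is finite \'etale over \(A[\varpi][1/p]\). The property passes to direct factors, to finite products and to flat base changes of \(A\). Adjoining a further root of \(p\) multiplies \(e\) and \(\eps\) by the same factor.

For a \(C\)-module \(E\), the \(C\)-linear map \(x\mapsto\gamma\cdot(1\otimes x)\) shows that \(\varpi^\eps\cdot\mathrm{id}_E\) factors through \(C\otimes_{A[\varpi]}E\). Together with (1), this gives the following, also for modules over the quotients by \(\varpi^c\):
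\begin{equation}\label{EqChange}
\begin{gathered}
\text{a \(C\)-module which is \(\alpha\)-projective over one of \(A[\varpi]\) and \(C\)}\\
\text{is \((\alpha+\eps)\)-projective over the other.}
\end{gathered}
\end{equation}

\begin{definition}\label{DefTransform}
Assume \(18p\eps\leq e\), and put \(c=4\eps+2\). Let \(C\) be \(\eps\)-smooth and let \(E\) be a finite \(\varpi\)-torsion-free \(C\)-module. A \emph{Frobenius transform} of \(E\) is a finite \(\varpi\)-torsion-free \(C\)-module \(E'\) together with an isomorphism \(E'/\varpi^c\cong F_*(E/\varpi^{pc})\).
\end{definition}

\begin{proposition}\label{Transform}
Keep the assumptions of Definition \ref{DefTransform}.
\begin{enumerate}
\item If \(E\) is \((4\eps+1)\)-projective, then it has a \(4\eps\)-projective Frobenius transform.
\item Let \(E_1',E_2'\) be Frobenius transforms of \(E_1,E_2\), with \(E_1'\) \(4\eps\)-projective. For every map \(g\colon E_1\to E_2\) there is a map \(g'\colon E_1'\to E_2'\) congruent to \(F_*g\) modulo \(\varpi^2\). If \(g\) is an isomorphism, so is \(g'\).
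\item Suppose in addition that \(E_2'\) is \(4\eps\)-projective and \(\varpi E_2\subseteq E_1\subseteq E_2\). Then \(E_1'\) is isomorphic to a module between \(\varpi E_2'\) and \(E_2'\).
\end{enumerate}
\end{proposition}

\begin{proof}
(1): By \eqref{EqChange}, \(E\) is \((5\eps+1)\)-projective over \(A[\varpi]\), and \(5\eps+1\leq 3\eps p\). The module \(F_*(A[\varpi]/p)\) is finite free over \(A[\varpi]/\varpi^{e/p}\), with basis \(x_1^ix_2^j\varpi^l\) for \(0\leq i,j,l<p\). The element \(\varpi\) acts on a Frobenius pushforward as \(\varpi^p\). Hence \(\overline E=F_*(E/p)\) is \(3\eps\)-projective over \(A[\varpi]/\varpi^{e/p}\), and so \(4\eps\)-projective over \(C/\varpi^{e/p}\). Since \(E\) is \(\varpi\)-torsion-free, the kernel of \(\varpi^j\) on \(\overline E\) is \(\varpi^{e/p-j}\overline E\). Lemma \ref{Lifting} (2) gives the transform, because \(e/p-12\eps\geq4\eps+2\).

(2): This is Lemma \ref{Lifting} (1).

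(3): Apply (2) to the inclusion \(E_1\to E_2\) and to \(\varpi^p\colon E_2\to E_1\). We get maps in both directions between \(E_1'\) and \(E_2'\), and both composites are congruent to \(\varpi\) modulo \(\varpi^2\). So both composites are \(\varpi\) times an automorphism.
\end{proof}

\section{Construction of Covers from Perfectoid Towers}\label{SecCovers}

This section is devoted to the existence of \(\eps\)-smooth covers (Theorem \ref{SmoothCover}). Throughout, \(A\) is a base ring.

\subsection{Covers which are \'etale on the generic fiber}

\begin{lemma}\label{Newton}
Let \(C=A[y_1,\dots,y_r]/J\) be finite and torsion-free over \(A\), with \(C[1/p]\) regular. There is \(N_0\) with the following property. If \(D\) is \(p\)-adically complete and \(p\)-torsion-free, then every ring map \(g\colon A[y]\to D\) with \(g(J)\subseteq p^{N_0}D\) is congruent modulo \(p\) to a ring map which kills \(J\).
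\end{lemma}

\begin{proof}
We first show that \(\wOm_C[1/p]\) is locally free of rank two. Its generic rank is two. Let \(\mathfrak n\) be a maximal ideal of \(C[1/p]\). Then \(C'=C/(\mathfrak n\cap C)\) is a complete local domain of dimension one, so it is finite over a Cohen ring of its residue field \(\kappa\). Hence \(\wOm_{C'}[1/p]\) has dimension \(\rho\), where \([\kappa:\kappa^p]=p^\rho\). Let \(\mathfrak q\subset A\) lie under the maximal ideal of \(C'\). Kunz's formula for the regular ring \(A/p\) gives \(\hgt(\mathfrak q/p)=2-\rho\), so \(\hgt\mathfrak n\leq2-\rho\). By regularity, the fiber of \(\wOm_C\) at \(\mathfrak n\) has dimension at most \(\hgt\mathfrak n+\rho\leq2\). This proves the claim.

Put \(\Omega=(\wOm_A\otimes_AC)\oplus\bigoplus_j C\,dy_j\). The module \((J/J^2)[1/p]\) is projective of rank \(r\), so the conormal map \(d\colon J/J^2\to\Omega\) is split injective after inverting \(p\). Choose \(h\) and \(\sigma\colon\Omega\to J/J^2\) with \(\sigma d=p^h\), and put \(N_0=2h+1\).

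Suppose that \(g(J)\subseteq p^ND\) with \(N\geq N_0\). Then \(g\) induces a \(C\)-linear map \(\lambda\colon J/J^2\to p^ND/p^{2N}D\). The derivation
\[
\partial=p^{-h}\lambda\sigma d\colon A[y]\to p^{N-h}D/p^{2N-h}D
\]
agrees with \(g\) on \(J\). So \(g-\partial\) is a ring map \(A[y]\to D/p^{2N-2h}\) which kills \(J\). Lift it to \(g'\colon A[y]\to D\). Then \(g'\equiv g\bmod p^{N-h}\) and \(g'(J)\subseteq p^{N+1}D\). Repeating this step and passing to the limit gives the map.
\end{proof}

For a finite local complete intersection algebra \(B'=B[y_1,\dots,y_t]/I\), put
\[
\kappa(B'/B)=[I/I^2]-t\in K_0(B').
\]
This is the negative of the class of the cotangent complex. So it does not depend on the presentation, and it is additive in towers.

\begin{lemma}\label{CICover}
Let \(B\) be a Noetherian ring of dimension at most two, and let \(\kappa\in K_0(B)\) have rank zero. There is a finite faithfully flat local complete intersection \(B\)-algebra \(B'\) with \(\kappa+\kappa(B'/B)=0\) in \(K_0(B')\).
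\end{lemma}

\begin{proof}
For a line bundle \(L\), the thickening \(\Sym(L)/(L^{\otimes2})\) has class \([L^2]-[L]\), whose determinant is \(L\). So we may assume that \(\det\kappa\) is trivial. By Serre's splitting theorem, every class of rank zero with trivial determinant is \([E]-2\), where \(E\) is a vector bundle of rank two with trivial determinant.

Let \(E\) be such a bundle. By the same theorem, \(\Sym^3E\) has a nowhere vanishing section. It defines a divisor \(\Spec B_1\subset\mathbb P(E)\) which is finite flat of degree three over \(B\). Let \(M\) be the restriction of \(\cO(1)\) to this divisor, and put \(\mu=[M]-1\). The module \(M\) is generated by three elements, so the Koszul complex gives \(\mu^3=0\). Hence, in \(K_0(B_1)\),
\[
[E]-2=[M]+[M^{-1}]-2=\mu^2,\qquad \kappa(B_1/B)=[M^{-3}]-[M^{-2}]=-\mu+3\mu^2.
\]
The thickenings by \(M\) and by \(M^{-1}\) have classes \(\mu+\mu^2\) and \(-\mu+2\mu^2\). Thickening \(B_1\) once by \(M\) gives a cover of \(B\) of class \(4([E]-2)\). Thickening it twice by \(M\) and once by \(M^{-1}\) gives a cover of class \(7([E]-2)\).

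Apply the first construction with \([E]-2=-2\kappa\), and then the second with \([E]-2=\kappa\). The total class is \(-8\kappa+7\kappa=-\kappa\).
\end{proof}

\begin{proposition}\label{EtaleCover}
Let \(C\supseteq A\) be a finite extension of domains with \(C[1/p]\) regular. Then there are a finite extension of domains \(C'\supseteq A\), with \(C'[1/p]\) \'etale over \(A[1/p]\), and a finite injective ring map \(f\colon C\to C'\) which is \(A\)-linear modulo \(p\).
\end{proposition}

\begin{proof}
The map \(A[1/p]\to C[1/p]\) is a local complete intersection, and these rings have dimension at most two. By Lemma \ref{CICover}, there is a nonzero finite \(C[1/p]\)-algebra \(B\) which is a local complete intersection over \(A[1/p]\), with \(\kappa(B/A[1/p])=0\). Choose generators \(y_1,\dots,y_t\) of \(B\) over \(A[1/p]\) which are integral over \(A\) and include the images of generators of \(C\) over \(A\). Let \(I\) be the kernel of \(A[y]\to B\). Then \((I/I^2)[1/p]\) is stably free of rank \(t\). After adding variables which map to zero, we may assume that it has a basis \(s_1^0,\dots,s_t^0\in I\).

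Choose monic polynomials \(g_j(y_j)\in I\), and put \(s_j=g_j(y_j)^2+ps_j^0\). Let \(A\langle y\rangle\) be the \(p\)-adic completion of \(A[y]\). Reducing modulo \(p\) shows that \(D_0=A\langle y\rangle/(s_1,\dots,s_t)\) is finite free over \(A\). The ideal \(ID_0[1/p]\) is proper and equal to its square. So there are \(h\geq0\) and \(0\neq w\in D_0\) with \(w^2=p^hw\) and \(wI=0\).

For a large integer \(m\), put \(q=p^{m+2}\) and
\[
D=A\langle y_1,\dots,y_t,z_1,\dots,z_t\rangle/(s_j-p^mz_j,\ z_j^q+py_j)_{1\leq j\leq t}.
\]
Modulo \(p\) the relations are \(g_j(y_j)^2\) and \(z_j^q\), so \(D\) is finite free over \(A\). In \(\Omega_{D/A}\) we have
\[
ds_j=p^mdz_j,\qquad p^{m+1}(dy_j+pz_j^{q-1}ds_j)=0.
\]
The matrix expressing the forms \(dy_j+pz_j^{q-1}ds_j\) in terms of the \(dy_j\) is the identity modulo \(p\). Hence \(\Omega_{D/A}[1/p]=0\), and \(D[1/p]\) is \'etale over \(A[1/p]\).

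The ring \(D/p^m\) is free over \(D_0/p^m\). Apply Lemma \ref{Idempotent} with \(\pi=p\) to a lift of \(w \bmod p^m\). We get \(w'\in D\) with \(w'^2=p^hw'\) and \(w'\equiv w\bmod p^{m-2h}\). For large \(m\) we have \(w'\neq0\). Choose a connected factor of \(D[1/p]\) on which the idempotent \(w'/p^h\) is \(1\), and let \(C'\) be the integral closure of \(A\) in it. Since \(w'I\subseteq p^{m-2h}D\), the map \(A[y]\to C'\) sends \(I\) into \(p^{m-3h}C'\). In particular, the defining equations of \(C\) map into \(p^{m-3h}C'\). For large \(m\), Lemma \ref{Newton} gives \(f\).

The map \(f\) is finite because it is finite modulo \(p\). The kernel of \(f|_A\) is a prime which does not contain \(p\). It is contained in the height one prime \(pA\), because \(A/p\to C'/p\) is injective. So it is zero, and \(f\) is injective.
\end{proof}

\subsection{Passing to the perfectoid tower}

Let \(A_n=A[p^{1/p^n}]\), regarded as an \(A\)-algebra through \(\varphi^n\). With transition maps induced by \(\varphi\), this is the perfectoid tower of the \(\delta\)-ring \(A\) from \cite[Theorem 1.2]{Ish}. Its colimit \(A_\infty\) is flat over \(A\), and the completion \(\widehat A_\infty\) is perfectoid.

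\begin{lemma}\label{AlmostPurity}
Let \(C\) be a finite torsion-free \(A\)-algebra with \(C[1/p]\) \'etale over \(A[1/p]\). Let \(C_n\) be the integral closure of \(A_n\) in \((C\otimes_AA_n)[1/p]\). For all large \(e=p^n\), the \(A_n\)-algebra \(C_n\) is \(\eps\)-smooth for some \(\eps\) with \(18p\eps\leq e\).
\end{lemma}

\begin{proof}
Let \(\mathfrak e\) be the separability idempotent of \(C[1/p]\). Fix \(\eta>0\) in \(\Z[1/p]\). Let \(D\) be the integral closure of \(\widehat A_\infty\) in \((C\otimes_A\widehat A_\infty)[1/p]\). By almost purity \cite[Theorem 7.9]{Sch}, \(D\) is almost finite \'etale over \(\widehat A_\infty\). So \(p^\eta\mathfrak e=\sum a_i\otimes b_i\) with \(a_i,b_i\in D\).

Approximate \(a_i,b_i\) \(p\)-adically by elements \(a_i',b_i'\in(C\otimes_AA_\infty)[1/p]\), so closely that they still lie in \(D\). Their characteristic polynomials have coefficients in \(A_\infty[1/p]\) which are integral over \(\widehat A_\infty\). The ring \(\widehat A_\infty\) is almost equal to its integral closure in \(\widehat A_\infty[1/p]\), and \(\widehat A_\infty\cap A_\infty[1/p]=A_\infty\). Hence \(p^\eta a_i'\) and \(p^\eta b_i'\) lie in \(C_n\) for large \(n\).

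Let \(\Gamma\) be \(C\otimes_AC\) modulo its \(p\)-power torsion. If the approximation is close enough, then
\[
p^\eta\mathfrak e-\textstyle\sum a_i'\otimes b_i'\in(\Gamma\otimes_AA_\infty)[1/p]\cap(\Gamma\otimes_A\widehat A_\infty)=\Gamma\otimes_AA_\infty.
\]
The last equality holds because \(\Gamma\otimes_AA_\infty\) and \(\Gamma\otimes_A\widehat A_\infty\) are \(p\)-torsion-free and agree modulo all powers of \(p\). Thus, for large \(n\) and \(\beta=3\eta e\), we can write \(\varpi^\beta\mathfrak e=\sum u_i\otimes v_i\) with \(u_i,v_i\in C_n\).

For \(x\in C_n\) we have \(\varpi^\beta x=\sum\Tr(xu_i)v_i\), and the traces lie in the normal ring \(A_n\). So \(C_n\) is \(\beta\)-projective. Consequently \(\varpi^\beta\) kills the \(p\)-power torsion of \(C_n\otimes_{A_n}C_n\), and \(\gamma=\varpi^\beta\sum u_i\otimes v_i\) satisfies Definition \ref{DefSmooth} (2) with \(\eps=2\beta\). As an integral closure, \(C_n\) is finite and reflexive over \(A_n\). It remains to take \(\eta\leq1/(108p)\).
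\end{proof}

\begin{theorem}\label{SmoothCover}
Let \(\varpi_0=p^{1/e_0}\). Let \(C\neq0\) be a finite \(A[\varpi_0]\)-algebra which is torsion-free over \(A\), with \(C[1/p]\) regular. For every sufficiently large \(e\), there are a finite algebra \(C^\dagger\) over \(C_e=C\otimes_{\Z_p[\varpi_0]}\Z_p[\varpi]\) and a \(\Z_p[\varpi]\)-algebra map \(j\colon A[\varpi]\to C^\dagger\) with the following properties.
\begin{enumerate}
\item Through \(j\), the ring \(C^\dagger\) is \(\eps\)-smooth for some \(\eps\) with \(18p\eps\leq e\).
\item For \(x\in A\), the image of \(x\) under \(A\to C\to C^\dagger\) is congruent to \(j(x)^e\) modulo \(p\).
\item Through \(A\to C\to C^\dagger\), the ring \(C^\dagger\) is torsion-free over \(A\), and \(C^\dagger\otimes_A\Frac A\) is free of positive rank over \(C_e\otimes_A\Frac A\).
\end{enumerate}
\end{theorem}

\begin{proof}
Replace \(C\) by its normalization, which is a finite product of domains with the same generic fiber. Apply Proposition \ref{EtaleCover} to each factor. Take the product of the resulting rings, repeating factors so that the degree over each factor of \(C\) is the same. We get \(f\colon C\to C'\) of constant positive generic degree.

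Apply Lemma \ref{AlmostPurity} to \(C'\), with \(e=p^n\geq e_0\). Both \(f(\varpi_0)\) and \(\varpi^{e/e_0}\) are roots of the separable polynomial \(T^{e_0}-p\) in \(C_n'[1/p]\). Let \(C^\dagger\) be the direct factor of the normal ring \(C_n'\) on which they agree, and let \(j\) be its structure map from \(A_n=A[\varpi]\). Then (1) holds. Statement (2) holds because \(f\) is \(A\)-linear modulo \(p\) and \(\varphi^n(x)\equiv x^e\bmod p\). Finally, \(C^\dagger[1/p]\) is free of rank \(p^{2n}\) over \((C'\otimes_{\Z_p[\varpi_0]}\Z_p[\varpi])[1/p]\), which gives (3).
\end{proof}

\section{Frobenius Towers in Dimension Three}\label{SecGluing}

In this section, we prove our main result (Theorem \ref{TowerDimThree}). Until its statement, \((R,\mathfrak m,k)\) is a three-dimensional complete Noetherian \emph{normal} local domain of mixed characteristic with \(k\) perfect. Put \(W=W(k)\).

\subsection{A blow-up with two charts}

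\begin{lemma}\label{Blowup}
There is a system of parameters \(p,a,b\) of \(R\) such that the normalized blow-up \(Y\to\Spec R\) of the ideal \((a,b)\) has regular generic fiber \(Y[1/p]\).
\end{lemma}

\begin{proof}
The scheme \(X=\Spec R[1/p]\) is a normal excellent surface, and its closed points have residue fields finite over \(W[1/p]\). We use the following form of Bertini's theorem: \emph{if \(Z\subseteq X\) is regular and locally closed and \(u\in\cO(Z)\), then \(V(u-\lambda)\) is regular for all but finitely many \(\lambda\in\Z\).}

To see this, let \(\Omega_Z\) be the sheaf of differentials of \(Z\) obtained from \(\wOm_R\). Its fiber at a closed point is the cotangent space, so it is locally free, and \(V(u-\lambda)\) is regular away from the zero locus of \(du\). Each reduced irreducible component of this locus is open in the spectrum of a finite extension of a power series ring over \(W\). On it all partial derivatives of \(u\) vanish, so \(u\) is algebraic over \(W[1/p]\). Thus \(u-\lambda\) is invertible on the component for all but at most one \(\lambda\).

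Let \(\Sigma\) be the finite singular set of \(X\). By Lipman's theorem \cite{Lip}, there is a resolution \(\widetilde X\to X\) which is the blow-up of an ideal \(J\) with \(V(J)=\Sigma\). Put \(I=J\cap\mathfrak m\), so that \(V(I)\cap V(p)=\{\mathfrak m\}\). Let \(a_0,b_0\) be general \(\Z\)-linear combinations of generators of \(I\). The exceptional locus is a curve in characteristic zero, so \(a_0,b_0\) generate the invertible ideal \(I\cO_{\widetilde X}\) along it. This property is not affected by adding elements of \(I^2\). By prime avoidance, we may therefore assume that \(p,a_0,b_0\) is a system of parameters.

Choose \(a_1\in pI^2\) which vanishes on no component of \(V(a_0)\cap X\). Put \(a=a_0+\lambda a_1\) for a general \(\lambda\in\Z\). By Bertini's theorem, \(V(a)\cap X\) is regular outside a finite set \(S\supseteq\Sigma\). Next choose \(b_1\in pI^2\) which is nonzero at each point of the finite set \((S\cup(V(a,b_0)\cap X))\setminus\Sigma\). Put \(b=b_0+\lambda'b_1\) for a general \(\lambda'\in\Z\). Then the points of \(V(a,b)\cap X\) outside \(\Sigma\) lie outside \(S\cup V(b_1)\), and by Bertini's theorem \((a,b)\) generates the maximal ideal at each of them.

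Hence the blow-up of \((a,b)\) is regular over \(X\setminus\Sigma\). Near \(\Sigma\), the ideal \((a,b)\cO_{\widetilde X}=I\cO_{\widetilde X}\) is invertible and relatively ample, so \(\widetilde X\) is finite and birational over this blow-up. It is therefore its normalization.
\end{proof}

\begin{notation}\label{Charts}
Put \(\Lambda=W[[a,b]]\subseteq R\), and let \(P\) be the blow-up of \(\Spec\Lambda\) along \((a,b)\). Then \(Y\) is finite over \(P\). Consider
\[
U_1=\Spec\Lambda[b/a]_{(p,a,b/a)},\qquad U_2=\Spec\Lambda[a/b],\qquad U_{12}=U_1\cap U_2=U_1[a/b].
\]
The special fibers of \(U_1\) and \(U_2\) cover that of \(P\), because the complement of the latter is the curve \(\Spec k[[a]]\) given by \(b/a=0\).

Let \(A_1,A_2,A_{12}\) be the \(p\)-adic completions of the three coordinate rings. They are base rings, with \(p\)-bases \((a,b/a)\) or \((b,a/b)\). The ring \(A_{12}/p\) is a Dedekind domain, so \(\dim A_{12}=2\). Let \(B_1,B_2,B_{12}\) be the finite torsion-free algebras over these rings given by \(\cO_Y\). By excellence, the completion maps are regular. So each \(B_i[1/p]\) is regular.

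For a finite \(A_i\)-module \(G\) with \(i=1,2\), we write \(G|=G\otimes_{A_i}A_{12}\). This is the \(p\)-adic completion of a localization of \(G\), and it is exact in \(G\).
\end{notation}

\begin{construction}\label{Covers}
Apply Theorem \ref{SmoothCover} to \(B_1\) and \(B_2\) with a common root \(\varpi_0\) of \(p\). We get algebras \(C_1^0\) and \(C_2^0\). Let \(T\) be the integral closure of \(A_{12}\) in the reduced ring
\[
\bigl(C_1^0|\otimes_{B_{12}[\varpi_0]}C_2^0|\bigr)\otimes_{A_{12}}\Frac A_{12}.
\]
The ring \(T[1/p]\) is normal of dimension at most one, hence regular. Apply Theorem \ref{SmoothCover} to \(T\), and let \(C_{12}\) be the result, an algebra over \(\Z_p[\varpi]\). Put \(C_i=C_i^0\otimes_{\Z_p[\varpi_0]}\Z_p[\varpi]\). We have maps of \(B_{12}[\varpi]\)-algebras
\[
C_1|\longrightarrow C_{12}\longleftarrow C_2|.
\]

By Theorem \ref{SmoothCover} (2), inverting a subset of \(A_i\) in \(C_i/p^m\) has the same effect as inverting its image under \(j\). So \(C_i|\) is also the base change of \(C_i\) to \(A_{12}\) through \(j\). Hence there is one \(\eps\) with \(18p\eps\leq e\) such that all five rings \(C_1,C_2,C_1|,C_2|,C_{12}\) are \(\eps\)-smooth, each through its own map \(j\). By Theorem \ref{SmoothCover} (3), \(C_{12}\) is torsion-free of constant positive generic rank over each \(C_i|\).

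Frobenius transforms are compatible with \(G\mapsto G|\), and with restriction of scalars from \(C_{12}\) to \(C_i|\).
\end{construction}

\subsection{Extending modules from the overlap}

Let \(C\) be one of \(C_1|,C_2|,C_{12}\). We call a finite \(\varpi\)-torsion-free \(C\)-module \(L\) \emph{Cohen--Macaulay} if \(L/\varpi\) has no nonzero submodule of finite length. This property is not changed by restriction of scalars along finite maps. Since \(A_{12}/p\) is a Dedekind domain, it means that \(L\) is projective, or equivalently reflexive, over the two-dimensional regular ring \(A_{12}[\varpi]\) through \(j\). In particular, \(C\) itself is Cohen--Macaulay.

By \eqref{EqChange}, a Cohen--Macaulay module \(L\) is \(\eps\)-projective over \(C\). Every Frobenius transform \(L'\) of \(L\) is Cohen--Macaulay, because \(L'/\varpi\) is filtered by copies of \(F_*(L/\varpi)\). By Proposition \ref{Transform}, a transform exists and is unique up to isomorphism. We denote it by \(\Phi(L)\). For a \(C_{12}\)-module, \(\Phi(L)\) is the same over \(C_{12}\) and over \(C_i|\).

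\begin{lemma}\label{Free}
For \(i=1,2\), the module \(C_{12}[1/p]^{\oplus2}\) is free over \(C_i|[1/p]\).
\end{lemma}

\begin{proof}
Put \(D=C_{12}[1/p]\) and \(D_i=C_i|[1/p]\). Both are regular of dimension at most one, and \(D\) is projective of constant rank over \(D_i\). Each is \'etale over a copy of \(A_{12}[1/p]\). So \(\wOm_{C_{12}}[1/p]\) and \(\wOm_{C_i|}[1/p]\) are free of rank two, and \(\Omega_{D/D_i}\) is the cokernel of a \(2\times2\) matrix over \(D\).

The residue fields have characteristic zero, so the different of \(D/D_i\) is the Fitting ideal of \(\Omega_{D/D_i}\). Thus it is principal, and \(\Hom_{D_i}(D,D_i)\cong D\). Therefore \(D\oplus D\) has trivial determinant over \(D_i\), and it is free by Steinitz's theorem.
\end{proof}

\begin{definition}
A \emph{gluing datum} consists of
\begin{enumerate}
\item \(\varpi\)-torsion-free \(4\eps\)-projective \(C_i\)-modules \(G_i\) for \(i=1,2\),
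\item a nonzero Cohen--Macaulay \(C_{12}\)-module \(G_{12}\), and
\item isomorphisms of \(C_i|\)-modules \(\theta_i\colon G_i|\to G_{12}\) for \(i=1,2\).
\end{enumerate}
\end{definition}

An arbitrary extension of a module from the overlap to a chart may be far from projective. We therefore extend by one power of \(\varpi\) at a time, and take a Frobenius transform after each step to restore the bound.

\begin{proposition}\label{Datum}
There is a gluing datum.
\end{proposition}

\begin{proof}
Put \(L=C_{12}^{\oplus2}\), and fix \(i\). Call a Cohen--Macaulay \(C_i|\)-module \emph{extendable} if it is isomorphic to \(G|\) for a \(\varpi\)-torsion-free \(4\eps\)-projective \(C_i\)-module \(G\). It suffices to show that \(\Phi^m(L)\) is extendable for all large \(m\). Then \(G_{12}=\Phi^m(L)\) works for both values of \(i\).

We claim that if \(\varpi N'\subseteq N\subseteq N'\) are Cohen--Macaulay and \(N'\) is extendable, then \(\Phi(N)\) is extendable. Write \(N'=G|\). The module \(N'/\varpi\) is a localization of \(G/\varpi\). So there is a \(C_i\)-module \(H\) with \(\varpi G\subseteq H\subseteq G\) and \(H|=N\). Multiplication by \(\varpi^{4\eps+1}\) on \(H\) factors as
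\[
H\subseteq G\xrightarrow{\varpi^{4\eps}}G\xrightarrow{\varpi}H,
\]
so \(H\) is \((4\eps+1)\)-projective. By Proposition \ref{Transform} (1), it has a \(4\eps\)-projective transform \(H'\). Then \(H'|\cong\Phi(N)\), which proves the claim.

By Lemma \ref{Free}, there is a finite free \(C_i|\)-module \(E\) with \(\varpi^mE\subseteq L\subseteq E\) for all large \(m\). Put \(L_l=E\cap\varpi^{-l}L\) for \(0\leq l\leq m\). As an intersection of reflexive lattices, \(L_l\) is Cohen--Macaulay. We have \(L_0=L\), \(L_m=E\) and \(\varpi L_{l+1}\subseteq L_l\subseteq L_{l+1}\).

We show by descending induction on \(l\) that \(\Phi^{m-l}(L_l)\) is extendable. This is clear for \(l=m\). Suppose that \(N'=\Phi^{m-l-1}(L_{l+1})\) is extendable. By repeated use of Proposition \ref{Transform} (3), the module \(N=\Phi^{m-l-1}(L_l)\) is isomorphic to a module between \(\varpi N'\) and \(N'\). By the claim, \(\Phi(N)=\Phi^{m-l}(L_l)\) is extendable. The case \(l=0\) finishes the proof.
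\end{proof}

\subsection{Construction of the tower}

\begin{theorem}\label{TowerDimThree}
Every three-dimensional complete Noetherian local domain \(R\) of mixed characteristic with perfect residue field has a Frobenius tower of modules.
\end{theorem}

\begin{proof}
The normalization of \(R\) is finite and local, so we may assume that \(R\) is normal. Put \(Y[\varpi]=Y\otimes_{\Z_p}\Z_p[\varpi]\).

A gluing datum gives finite \(B_i[\varpi]\)-modules \(G_i\) and a \(B_{12}[\varpi]\)-linear isomorphism \(\theta_2^{-1}\theta_1\colon G_1|\to G_2|\). Modulo \(p^m\), this is a descent datum for the faithfully flat cover of \(P\otimes\Z/p^m\) by \(U_1\) and \(U_2\). By descent and Grothendieck's existence theorem, we get a \(\varpi\)-torsion-free coherent sheaf \(\cG\) on \(Y[\varpi]\). We also regard it as a sheaf on \(P\).

Choose \(4\eps\)-projective Frobenius transforms \(G_1',G_2',G_{12}'\) of the three modules. By Proposition \ref{Transform} (2), there are isomorphisms \(\theta_i'\colon G_i'|\to G_{12}'\) congruent to \(F_*\theta_i\) modulo \(\varpi\). These form a new gluing datum, and its sheaf \(\cG'\) satisfies
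\begin{equation}\label{EqSheaf}
\cG'/\varpi\cong F_*(\cG/\varpi^p)
\end{equation}
as modules over \(\cO_Y/p\).

Take a gluing datum from Proposition \ref{Datum}, with sheaf \(\cG_0\). The ample line bundle \(\cO_P(1)\) is trivial on \(U_1\) and \(U_2\). Twisting \(\cG_0\) by a power of it only multiplies \(\theta_2\) by a unit, so the twist again comes from a gluing datum. By Serre vanishing, we may assume that \(H^1(P,\cG_0/\varpi)=0\). Define \(\cG_{n+1}=\cG_n'\) and
\[
M_n=H^0(P,\cG_n).
\]
This is a finite \(\varpi\)-torsion-free \(R[\varpi]\)-module.

If \(H^1(P,\cG_n/\varpi)=0\), then \(H^1(P,\cG_n/\varpi^p)=0\), and \eqref{EqSheaf} gives \(H^1(P,\cG_{n+1}/\varpi)=0\). So this vanishing holds for all \(n\). By Nakayama's lemma, \(H^1(P,\cG_n)=0\). Therefore \(H^0(P,\cG_n/\varpi^l)=M_n/\varpi^l\) for all \(l\). Taking global sections of \eqref{EqSheaf} yields
\[
M_{n+1}/\varpi\cong F_*(M_n/\varpi^p).
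\]
Finally, \(G_{12}\) is nonzero and Cohen--Macaulay, so \(\cG_0/\varpi\) is nonzero at the generic point of the special fiber of \(P\). That fiber is birational to \(\Spec k[[a,b]]\). Hence \(\dim M_0/\varpi=2\) and \(\dim M_0=3\).
\end{proof}

\begin{corollary}\label{CorLimCM}
Let \(R\) be a complete Noetherian local ring of dimension at most three whose residue field is perfect of characteristic \(p\). Then \(R\) has a lim Cohen--Macaulay sequence.
\end{corollary}

\begin{proof}
After dividing by a minimal prime of maximal dimension, we may assume that \(R\) is a domain. If \(\dim R\leq2\), take the constant sequence given by the normalization. If \(p=0\) in \(R\), use \cite[Theorem 5.4]{BHM}. Otherwise combine Theorem \ref{TowerDimThree} with Proposition \ref{TowerLimCM}.
\end{proof}

\begin{remark}\label{RemDim}
The hypothesis on the dimension is used in three places. Lemma \ref{Blowup} resolves the generic fiber with two equations. Lemma \ref{CICover} is a computation on a surface. Construction \ref{Covers} and Lemma \ref{Free} need the generic fiber of the overlap to be a curve.
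\end{remark}

\section{Examples}

We close with two examples which compare Theorem \ref{TowerDimThree} with the constructions of towers of rings. Let \(k\) be a perfect field of characteristic \(p\).

\begin{example}[A ring without a perfectoid tower]
The ring
\[
R=W(k)[[x,y,z]]/(p^2+x^p+yz)
\]
is a three-dimensional domain. By \cite{Yam}, there is no perfectoid tower arising from \((R,(p))\). It nevertheless has a Frobenius tower of modules by Theorem \ref{TowerDimThree}.
\end{example}

\begin{example}[Abelian surfaces]
Let \(\mathcal A\) be an Abelian scheme of relative dimension two over \(W(k)\), with an ample line bundle \(\mathcal L\). Let \(S\) be the completion of \(\bigoplus_{m\geq0}H^0(\mathcal A,\mathcal L^m)\) at its homogeneous maximal ideal. Choose \(f\in H^0(\mathcal A,\mathcal L)\) which is nonzero modulo \(p\), and put \(R=S/(p-f)\).

Filter \(R\) by degree, with \(p\) in degree one. The associated graded ring is the ring of sections of the special fiber, so \(R\) is a three-dimensional domain of mixed characteristic. Since \(H^1(\mathcal A_k,\cO)\neq0\), the ring \(S/p\) has depth two. Hence \(R\) has depth two and is not Cohen--Macaulay.

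The construction of \cite{Ish} applies when \(S\) is a \(\delta\)-ring, as for the canonical lift of an ordinary Abelian surface. Theorem \ref{MainLimCM} gives a lim Cohen--Macaulay sequence over \(R\) for every \(\mathcal A\), including those with supersingular reduction.
\end{example}

\begin{thebibliography}{OAI2}

\bibitem[Ach]{Ach} P. Achinger, \emph{Wild ramification and \(K(\pi,1)\) spaces}, Invent. Math. 210 (2017).

\bibitem[AC]{AC} C. Anghel and F. Chindea, \emph{Geometric obstructions to lim Cohen--Macaulay sequences}, arXiv:2611.41725.

\bibitem[BHM]{BHM} B. Bhatt, M. Hochster and L. Ma, \emph{Lim Cohen--Macaulay sequences of modules}, arXiv:2410.18372.

\bibitem[Che]{Chen} L. Chen, \emph{A local cohomology obstruction to small Cohen--Macaulay modules}, arXiv:2609.24142.

\bibitem[Elk]{Elk} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973).

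\bibitem[Fer]{Fer} D. Ferrand, \emph{Courbes gauches et fibr\'es de rang 2}, C. R. Acad. Sci. Paris 281 (1975).

\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[HIS]{HIS} K. Hayashi, S. Ishiro and K. Shimomoto, \emph{An application of Fontaine's monoidal maps to perfectoid towers}, arXiv:2602.21605.

\bibitem[INS]{INS} S. Ishiro, K. Nakazato and K. Shimomoto, \emph{Perfectoid towers and their tilts: with an application to the \'etale cohomology groups of local log-regular rings}, Algebra Number Theory 19 (2025).

\bibitem[IS]{IS} S. Ishiro and K. Shimomoto, \emph{\(\delta\)-rings, perfectoid towers, and lim Cohen--Macaulay sequences}, arXiv:2509.06527.

\bibitem[Ish]{Ish} R. Ishizuka, \emph{Perfectoid towers generated from prisms}, arXiv:2409.15785.

\bibitem[Ked]{Ked} K. S. Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. 14 (2005).

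\bibitem[Lip]{Lip} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).

\bibitem[OAI1]{OAI1} OpenAI, \emph{A complete local domain without a small Cohen--Macaulay module}, preprint (2026), github.com/openai/math.

\bibitem[OAI2]{OAI2} OpenAI, \emph{Positivity of Serre's intersection multiplicity}, preprint (2026), github.com/openai/math.

\bibitem[Sch]{Sch} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[Yam]{Yam} T. Yamaguchi, \emph{Noetherian local rings without perfectoid towers}, arXiv:2610.32577.

\end{thebibliography}

\end{document}
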